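\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Optimal regularity in the vector-valued Signorini problem
with a nonsmooth convex constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The paper studies maps that minimize the Dirichlet integral while
their values on a flat part of the boundary are confined to a closed
convex set $K$. For every $K$, such maps are Lipschitz up to the
boundary, and they need not be differentiable there. For every
polyhedron $K$, the gradient is H\"older continuous, and we identify
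the optimal exponent in all dimensions.
\end{abstract}

\section{Introduction}

This paper deals with the boundary regularity of vector-valued
harmonic functions whose traces are constrained to a closed convex
set $K\subset\mathbb R^m$. We begin with the history of the question.

When $K$ is a half-line, one obtains the scalar Signorini problem,
also called the thin obstacle problem. Its solutions were shown to be
of class $C^{1,\alpha}$ in~\cite{C79}. The optimal class is
$C^{1,1/2}$. This was proved in~\cite{R78} for planar domains and
in~\cite{AC04} for all dimensions. The frequency function and the
Weiss energy were brought to the problem in~\cite{ACS08}
and~\cite{GP09}.

Variational inequalities for vector-valued functions were studied
in~\cite{HW79}, and H\"older continuity in the presence of thin
obstacles in~\cite{K86}. The results closest to ours are due to
Arkhipova and Uraltseva; see~\cite{AU86} and the account
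in~\cite{APS21}. They established $C^{1,\alpha}$ regularity for
diagonal elliptic systems when the convex set $K$ has a smooth
boundary. Related problems for minimal surfaces and harmonic maps
appear in~\cite{HN81} and~\cite{DG94}. For constraints imposed
throughout the domain, we refer to~\cite{SY19}, \cite{FKS24},
and~\cite{L26}.

If $\partial K$ is smooth, the distance to $\partial K$ provides a
scalar unknown to which the scalar theory applies. At an edge or a
vertex of $K$, several constraints act at once, and this reduction is
lost. In general, there is no comparison principle either. To our
knowledge, the optimal regularity has remained open both for
arbitrary convex sets and for arbitrary polyhedra. We settle these
two questions for the Laplacian and a flat boundary, which is the
setting of~\cite{AC04}. Variable coefficients and curved boundaries
are not treated.

Section~\ref{sec lip} proves a Lipschitz estimate whose constant
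depends only on the dimension of the domain. It also shows that the
normal derivative exists, and obeys the boundary condition, at every
boundary point. Nothing is required of $K$ beyond being closed and
convex.

Section~\ref{sec poly} concerns polyhedra. We prove $C^{1,\alpha}$
regularity with the best possible exponent, the endpoint included.
This exponent is the threshold at which an explicit quadratic form
loses positivity on maps into the pointed parts of the tangent cones
of $K$. For planar domains, it equals $\min\{1/2,1-\theta/\pi\}$,
where $\theta$ is the largest opening angle of these cones. In higher
dimensions, it is comparable to $\pi-\theta$.

Section~\ref{sec ex} contains two examples. The first shows that a
solution may fail to be differentiable at a boundary point, so the
Lipschitz estimate is optimal. The second shows that the exponent of
a cone can depend on the dimension of the domain. In particular, the
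$C^{1,1/2}$ theorem of~\cite{AC04} becomes false when nonnegative
numbers are replaced by nonnegative definite matrices.

\section{Arbitrary convex sets}\label{sec lip}

Let $n\ge2$. We write points of $\mathbb R^n$ as $X=(x,y)$ with
$x\in\mathbb R^{n-1}$, and we identify $x$ with $(x,0)$. The symbols
$B_r^+(x_0)$ and $B_r'(x_0)$ denote the intersections of the open
ball $B_r(x_0)$ with $\{y>0\}$ and $\{y=0\}$. The center is omitted
when it is $0$.

Let $K\subset\mathbb R^m$ be nonempty, closed, and convex. A map
$u\in H^1(B_1^+,\mathbb R^m)$ is a \emph{solution for $K$} if
$u\in K$ almost everywhere on $B_1'$ and
\begin{align}\label{vi}
\int_{B_1^+}\nabla u\cdot\nabla\psi\ge0
\end{align}
for every $\psi\in H^1$ that vanishes near $\partial B_1$ and
satisfies $u+\psi\in K$ almost everywhere on $B_1'$. Equivalently,
$u$ minimizes the Dirichlet integral among these competitors. Such a
map is harmonic in $B_1^+$. The same terminology applies to other
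half-balls and, locally, to the half-space. The inward normal cone of
$K$ at $p\in K$ is
\begin{align*}
N_K(p)=\{\nu\in\mathbb R^m\,|\,\nu\cdot(q-p)\ge0
\text{ for all }q\in K\}.
\end{align*}

\begin{theorem}\label{thm lip}
Every solution $u$ for $K$ in $B_1^+$ has the following properties:
\begin{enumerate}
\item
It is locally Lipschitz in $B_1^+\cup B_1'$, and
\begin{align*}
\sup_{B_{1/2}^+}|\nabla u|\le M\|\nabla u\|_{L^2(B_1^+)}
\end{align*}
with $M$ depending only on $n$.
\item
At every $x_0\in B_1'$, the one-sided derivative $\partial_yu(x_0)$
exists, and $-\partial_yu(x_0)\in N_K(u(x_0))$.
\end{enumerate}
\end{theorem}

We need a lemma and a barrier.

\begin{lemma}\label{lem diff}
Let $w$ be the difference of two solutions for $K$ in the same
half-ball. Then the even extension of $|w|^2$ is subharmonic, and
$\int\eta^2|\nabla w|^2\le4\int|\nabla\eta|^2|w|^2$ for every smooth
$\eta$ compactly supported in the ball.
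\end{lemma}

\begin{proof}
Suppose $0\le\eta\le1$. By convexity, $-\eta w$ is admissible
in~\eqref{vi} for the first solution and $\eta w$ for the second.
Hence $\int\nabla w\cdot\nabla(\eta w)\le0$. By scaling, this holds
for all $\eta\ge0$, and the first claim follows. For the second,
replace $\eta$ by $\eta^2$ and use the Cauchy--Schwarz inequality.
\end{proof}

Constants in $K$ are solutions, so the lemma applies to $w=u-p$ for
$p\in K$. It also implies that a limit of solutions in $L^2$ is a
local limit in $H^1$, and is therefore a solution in every smaller
half-ball.

Our barrier is the harmonic polynomial
\begin{align}\label{barrier}
b_{x_0,\rho}(x,y)=\rho^{-2}\left(|x-x_0|^2+n\rho y-(n-1)y^2\right).
\end{align}
It is nonnegative on $\{y=0\}$, it vanishes at $x_0$, and it is at
least $1$ on the curved part of $\partial B_\rho^+(x_0)$. Its
$y$-derivative on $\{y=0\}$ equals $n/\rho$.

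\begin{proof}[Proof of Theorem~\ref{thm lip}.]
Put $L=\|\nabla u\|_{L^2(B_1^+)}$. In this proof, $M$ denotes
constants that depend only on $n$. Horizontal translates of $u$ are
solutions. Lemma~\ref{lem diff} and the mean value inequality,
applied to difference quotients, give $|\nabla_xu|\le ML$ in
$B_{7/8}^+$. In particular, the trace of $u$ is Lipschitz on
$B_{7/8}'$.

Choose a cutoff $\chi\ge0$ supported in $B_{7/8}'$ and equal to $1$
on $B_{13/16}'$. Let $P$ denote the Poisson integral of the
half-space, and write
\begin{align}\label{decomp}
u-u(0)=P[g]+h,\qquad g=\chi\,(u(\cdot,0)-u(0)).
\end{align}
The harmonic map $h$ vanishes on $B_{13/16}'$. By odd reflection, it
is smooth in $B_{3/4}$ with $|\nabla h|\le ML$. Thus $u$ is
continuous up to $B_{3/4}'$, and its oscillation in $B_{3/4}^+$ is at
most $ML$. Moreover, $\partial_yP[g]=P[g_1]$, where
$g_1=-(-\Delta)^{1/2}g$ has $L^2$ norm at most $ML$. Consequently,
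\begin{align*}
v(x)=-\lim_{y\to0}\partial_yu(x,y)
\end{align*}
exists almost everywhere and in $L^2(B_{3/4}')$. Green's formula
reads
\begin{align}\label{green}
\int_{B_1^+}\nabla u\cdot\nabla\psi=\int_{B_1'}v\cdot\psi
\end{align}
for $\psi$ supported in $B_{3/4}$. Take $\psi=\eta(q-u)$, where
$0\le\eta\le1$ and $q$ runs through a countable dense subset of $K$.
We find that $v\in N_K(u)$ almost everywhere.

Let $x_0\in B_{5/8}'$ be a point where $v(x_0)$ exists, is nonzero,
and lies in $N_K(u(x_0))$. Set $\nu=v(x_0)/|v(x_0)|$. The harmonic
function $\nu\cdot(u-u(x_0))$ is nonnegative on the flat boundary.
The maximum principle gives
\begin{align*}
\nu\cdot(u-u(x_0))\ge-ML\,b_{x_0,1/8}\qquad\text{in }B_{1/8}^+(x_0).
\end{align*}
Evaluate this at $(x_0,y)$, divide by $y$, and let $y\to0$. The
result is $|v(x_0)|\le ML$. Hence $|g_1|\le ML$ almost everywhere on
$B_{5/8}'$. Together with the $L^2$ bound on $g_1$, this yields
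$|\partial_yu|\le ML$ in $B_{1/2}^+$. Property~1 follows, its local
version by translation and scaling.

It is enough to check property~2 for $x_0\in B_{1/2}'$. Put
$N=N_K(u(x_0))$ and $D(y)=(u(x_0,y)-u(x_0))/y$. Given $\nu\in N$,
decompose $f=\nu\cdot(u-u(x_0))$ as in~\eqref{decomp}. Up to a term
that converges as $y\to0$, the bounded quantity $\nu\cdot D(y)$ is a
constant multiple of
\begin{align*}
\int\frac{\chi(x)f(x,0)}{(|x-x_0|^2+y^2)^{n/2}}\,dx.
\end{align*}
This integral is monotone in $y$ because $f(\cdot,0)\ge0$. Therefore,
the projection of $D(y)$ onto the linear span of $N$ converges.

The graph of $p\mapsto N_K(p)$ is closed, and $v$ is bounded near
$x_0$. Hence the essential supremum of $\dist(v,N)$ over $B_r'(x_0)$
tends to $0$ with $r$. For fixed small $r$, the vector
$-\partial_yu(x_0,y)$ differs by $o(1)$ from the Poisson integral of
$v$ taken over $B_r'(x_0)$. Since $N$ is a convex cone, we conclude
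that $\dist(-\partial_yu(x_0,y),N)\to0$. Averaging in $y$ gives
$\dist(-D(y),N)\to0$. Thus $-D(y)$ converges to an element of $N$.
\end{proof}

\begin{remark}\label{rem pointwise}
Formula~\eqref{green} has a converse. A harmonic map in $H^1$ that is
locally Lipschitz up to $B_1'$ is a solution for $K$ as soon as
$u\in K$ and $-\partial_yu\in N_K(u)$ almost everywhere on $B_1'$. In
particular, only the shape of $K$ near $u(B_1')$ matters.
\end{remark}

\section{Polyhedra}\label{sec poly}

We first define the exponent. Let $S$ be the upper unit hemisphere in
$\mathbb R^n$ and $\Sigma$ its equator. If $n=2$, then $\Sigma$
consists of two points. Put
\begin{align*}
\lambda_\gamma=\gamma(\gamma+n-2),\qquad
q_\gamma(\Phi)=\int_S\left(|\nabla\Phi|^2-\lambda_\gamma|\Phi|^2\right).
\end{align*}
For $1<\gamma<2$, the number $\lambda_\gamma$ lies strictly between
the first two Dirichlet eigenvalues of $S$. Hence every
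$\varphi\in H^{1/2}(\Sigma,\mathbb R^m)$ has a unique extension
$E_\gamma\varphi$ to $S$ annihilated by $\Delta_S+\lambda_\gamma$.
Set $Q_\gamma(\varphi)=q_\gamma(E_\gamma\varphi)$. The associated
bilinear forms are denoted by the same letters.

If $\varphi=\sum_k\varphi_k$ is the expansion in spherical harmonics,
then
\begin{align}\label{symbol}
Q_\gamma(\varphi)=\sum_k\Lambda_k\|\varphi_k\|_{L^2}^2,\qquad
\Lambda_k=2\,\frac{\Gamma\bigl(\frac{k+\gamma+n-1}2\bigr)
\Gamma\bigl(\frac{k+1-\gamma}2\bigr)}
{\Gamma\bigl(\frac{k+\gamma+n-2}2\bigr)
\Gamma\bigl(\frac{k-\gamma}2\bigr)}.
\end{align}
Indeed, separation of variables shows that $E_\gamma\varphi_k$ is a
multiple of
\begin{align*}
(1-y^2)^{k/2}\,{}_2F_1\left(\tfrac{k-\gamma}2,\tfrac{k+\gamma+n-2}2;
k+\tfrac{n-1}2;1-y^2\right)\varphi_k,
\end{align*}
and Gauss's connection formula gives the value and the derivative at
$y=0$. Observe that $\Lambda_1<0$, while $\Lambda_k>0$ for $k\ne1$.

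Let $C\ne\{0\}$ be a closed convex cone that is pointed, meaning that
it contains no line. Its \emph{opening} $\theta(C)\in[0,\pi)$ is the
largest angle between two nonzero vectors of $C$. Define
\begin{align*}
\alpha_n(C)=\inf\left\{\alpha\in(0,1)\,\big|\,
Q_{1+\alpha}(\varphi)\le0\text{ for some nonzero }
\varphi\in H^{1/2}(\Sigma,C)\right\}.
\end{align*}
Passing to a subcone can only increase this number.

Now let $K$ be a polyhedron, that is, a nonempty intersection of
finitely many closed half-spaces. We exclude the trivial case of an
affine subspace. The tangent cone $T_pK$ at $p\in K$ is the
orthogonal sum of a linear subspace and a pointed cone $C_p$, called
its \emph{pointed part}. Only finitely many cones $C_p$ occur. Set
\begin{align*}
\alpha_n^*(K)=\min_{C_p\ne\{0\}}\alpha_n(C_p),\qquad
\theta^*(K)=\max_{C_p\ne\{0\}}\theta(C_p).
\end{align*}

\begin{theorem}\label{thm poly}
Let $K$ be a polyhedron and $\alpha=\alpha_n^*(K)$. Then
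$0<\alpha\le1/2$, and every solution for $K$ in $B_1^+$ is locally of
class $C^{1,\alpha}$ in $B_1^+\cup B_1'$. There is a solution for $K$
that is not of class $C^{1,\beta}$ near $0$ for any $\beta>\alpha$.
\end{theorem}

The proof rests on four lemmas. The first one connects $\alpha_n(C)$
with homogeneous solutions.

\begin{lemma}\label{lem hom}
Let $C\ne\{0\}$ be a pointed closed convex cone of opening $\theta$.
\begin{enumerate}
\item
There is $c_n>0$ depending only on $n$ such that
\begin{align*}
c_n(\pi-\theta)\le\alpha_n(C)\le\alpha_2(C)
=\min\{1/2,\,1-\theta/\pi\}.
\end{align*}
Moreover, $\alpha_n(C)$ is nonincreasing in $n$.
\item
For $\gamma=1+\alpha_n(C)$, the form $Q_\gamma$ is nonnegative on
$H^{1/2}(\Sigma,C)$, and there is a nonzero solution for $C$
homogeneous of degree $\gamma$.
\item
A nonzero solution for $C$ homogeneous of degree
$\mu\in[0,1+\alpha_n(C))$ is either a constant or a map $-y\nu$ with
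$\nu\in N_C(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta'=\max\{\theta,\pi/2\}$. Then
$|a|\sin\theta'\le|a+b|$ for all $a,b\in C$. Let $\varphi\ne0$ take
values in $C$. As $C$ is pointed, $\int_\Sigma\varphi\ne0$. The two
vectors $\frac12\int_\Sigma(1\pm x_i)\varphi$ lie in $C$ and add up
to $\int_\Sigma\varphi$. Estimating their difference, we obtain
$\|\varphi_1\|\sin\theta'\le M\|\varphi_0\|$ with $M=M(n)$. If
$\gamma=1+\alpha$ and $\alpha\le1/2$, formula~\eqref{symbol} gives
$\Lambda_0\ge1/(M\alpha)$ and $|\Lambda_1|\le M\alpha$. Thus
$Q_\gamma(\varphi)>0$ when $\alpha$ is less than a small dimensional
multiple of $\sin\theta'$. Since $\sin\theta'\ge(\pi-\theta)/\pi$,
the lower bound in assertion~1 follows.

If $u=|X|^\gamma\Phi(X/|X|)$ with $\gamma>1$ and $\Phi\in H^1(S)$,
integration by parts in the radial variable yields
\begin{align}\label{polar}
\int_{\{y>0\}}\nabla u\cdot\nabla\psi
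=\int_0^\infty r^{\gamma+n-3}\,q_\gamma(\Phi,\psi(r\,\cdot))\,dr
\end{align}
for $\psi\in H^1$ with bounded support. Suppose $u$ is a nonzero
solution for $C$ and $\gamma<2$. Both $\psi=\eta(|X|)u$ and its
negative are admissible when $0\le\eta\le1$. Hence
$q_\gamma(\Phi)=0$. Since $u$ is harmonic, $\Phi=E_\gamma\varphi$
with $\varphi\ne0$. We have shown that
\begin{align}\label{degree}
\gamma\ge1+\alpha_n(C)
\end{align}
whenever $\gamma\in(1,2)$ is the degree of a nonzero homogeneous
solution.

Next, we prove assertion~2 assuming that the set defining
$\alpha_n(C)$ is nonempty. Nonnegativity of $Q_\gamma$ follows by
continuity from smaller degrees. Choose $\gamma_j\to\gamma$ and
$C$-valued $\varphi^j$ of unit $L^2$ norm with
$Q_{\gamma_j}(\varphi^j)\le0$. By Stirling's formula,
$\Lambda_k\ge ck$ for $k\ge2$, with $c>0$ independent of $j$. So
$\varphi^j$ is bounded in $H^{1/2}$. A subsequence converges in $L^2$
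to a $C$-valued $\varphi\ne0$, and $Q_\gamma(\varphi)=0$ by Fatou's
lemma. Minimality gives $Q_\gamma(\varphi,\tilde\varphi)\ge0$ for all
$C$-valued $\tilde\varphi$. Let $\Phi=E_\gamma\varphi$, and define
$u$ as above. If $\psi$ is admissible, then
$r^\gamma\varphi+\psi(r\,\cdot)$ is $C$-valued on $\Sigma$ for almost
every $r$. The integrand in~\eqref{polar} is then nonnegative, so $u$
is a solution.

For $n=2$, let $a$ and $b$ be the two values of $\varphi$. Solving
the ordinary differential equation for $E_\gamma\varphi$, we find
\begin{align*}
Q_{1+\alpha}(\varphi)=\frac{1+\alpha}{\sin\pi\alpha}
\left((|a|^2+|b|^2)\cos\pi\alpha+2\,a\cdot b\right).
\end{align*}
This gives the stated value of $\alpha_2(C)$. A homogeneous solution
remains one when an idle horizontal variable is added. By induction
and the derivation of~\eqref{degree}, the set defining $\alpha_n(C)$
is nonempty for every $n$, and $\alpha_{n+1}(C)\le\alpha_n(C)$.

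It remains to prove assertion~3. Theorem~\ref{thm lip} excludes
$0<\mu<1$ and shows that $u$ is constant if $\mu=0$.
Inequality~\eqref{degree} excludes $\mu>1$. If $\mu=1$, Green's
formula on $S$ for $u$ and $y$ gives $\int_\Sigma u=0$. Since $C$ is
pointed, $u$ vanishes on $\{y=0\}$. Odd reflection shows that
$u=-y\nu$, and the boundary condition says that $\nu\in N_C(0)$.
\end{proof}

The second lemma says that a solution pressed against a face lies in
that face. Its proof tests the normal derivative against a supporting
vector at a maximum point of the distance to a convex set, after
subtracting a barrier. This device comes from the maximum principle
and the Hopf lemma for systems; see~\cite{W75} and~\cite{P08}.

\begin{lemma}\label{lem face}
Let $C$ be a polyhedral cone, $\nu\in N_C(0)$, and
$F=C\cap\nu^\perp$. There is $\delta>0$ such that every solution for
$C$ with $|u+y\nu|\le\delta$ in $B_1^+$ maps $B_{1/2}'$ into $F$.
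\end{lemma}

\begin{proof}
Each of the finitely many generators of $C$ either lies in $F$ or has
a positive scalar product with $\nu$. Hence there is $c>0$ such that
$\nu\cdot p\ge c\dist(p,F)$ for $p\in C$. Take $\delta<c/(4n)$.

Put $w=u+y\nu$ and $d=\dist(w,F)$. The function $d$ is subharmonic
and does not exceed $\delta$. Fix $x_0\in B_{1/2}'$, and suppose
$d-\delta b_{x_0,1/4}$ has a positive maximum over the closure of
$B_{1/4}^+(x_0)$. This maximum is attained at some
$x_1\in B_{1/4}'(x_0)$, and $d(x_1)>0$. Let $p$ be the point of $F$
nearest to $u(x_1)$, and let $e=(u(x_1)-p)/d(x_1)$. We have
$e\cdot(w-p)\le d$ with equality at $x_1$. Therefore,
\begin{align*}
e\cdot\partial_yw(x_1)\le\delta\,\partial_yb_{x_0,1/4}(x_1)=4n\delta<c.
\end{align*}
On the other hand, $e\cdot\partial_yu(x_1)\ge0$ by property~2 in
Theorem~\ref{thm lip}, since $p\in C$. Also,
$e\cdot\nu=\nu\cdot u(x_1)/d(x_1)\ge c$. Adding these inequalities,
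we reach a contradiction. Thus
$d(x_0)\le\delta b_{x_0,1/4}(x_0)=0$.
\end{proof}

We now recall the monotonicity formulas of Almgren and Weiss;
cf.~\cite{ACS08} and~\cite{GP09}. Let $u\not\equiv0$ be a solution
for a closed convex cone in $B_R^+$. Write
\begin{align*}
D(r)=\int_{B_r^+}|\nabla u|^2,\qquad H(r)=\int_{rS}|u|^2,\qquad
\mu(r)=\frac{rD(r)}{H(r)}.
\end{align*}
The variations $\pm\eta(|X|)u$ and the radial deformations of the
domain preserve the constraint. For almost every $r$, they give
\begin{align*}
D(r)=\int_{rS}u\cdot\partial_ru,\qquad
rD'(r)=(n-2)D(r)+2r\int_{rS}|\partial_ru|^2.
\end{align*}
As in the scalar case, $H$ is positive, the frequency $\mu(r)$ is
nondecreasing, and it is constant only if $u$ is homogeneous.

Given $\gamma\in(1,2)$, put
$\Phi(t,\omega)=e^{-\gamma t}u(e^t\omega)$ for $\omega\in S$, and set
\begin{align*}
h(t)=\int_S|\Phi|^2,\qquad W(t)=(\mu(e^t)-\gamma)h(t),\qquad
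\kappa=2\gamma+n-2.
\end{align*}
The two identities above yield $h'=2W$ and
$W'=2\int_S|\partial_t\Phi|^2$. Differentiating
$W=e^{-\kappa t}D(e^t)-\gamma h$ directly, we also get
$W'=-\kappa W+q_\gamma(\Phi)+\int_S|\partial_t\Phi|^2$. Thus, for
almost every $t$,
\begin{align}\label{weiss}
h'=2W,\qquad W'=2\int_S|\partial_t\Phi|^2,\qquad
\kappa W=q_\gamma(\Phi)-\int_S|\partial_t\Phi|^2.
\end{align}

The third lemma is responsible for the endpoint exponent. It plays
the role that epiperimetric inequalities for negative energies play
in~\cite{CSV20}. It requires no classification of the homogeneous
solutions of degree $\gamma$.

\begin{lemma}\label{lem growth}
Let $C$ be a closed convex cone, $1<\gamma<2$, and $Q_\gamma\ge0$ on
$H^{1/2}(\Sigma,C)$. There is $\epsilon=\epsilon(n,\gamma)>0$ with
the following property. If $u\not\equiv0$ is a solution for $C$ in
$B_R^+$ and $\mu(e^t)\ge\gamma-\epsilon$ for some $t\le\log R$, then
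$h(t)\le2h(\log R)$.
\end{lemma}

\begin{proof}
Here $M$ denotes constants depending on $n$ and $\gamma$. Fix $s$
with $s+1\le\log R$, and put
\begin{align*}
J=\int_s^{s+1}\!\!\int_S|\partial_t\Phi|^2=\tfrac12(W(s+1)-W(s)).
\end{align*}
Let $\chi$ be a translate of a fixed smooth probability density,
supported in $(s,s+1)$. Define $\bar\Phi=\int\chi\Phi\,dt$. By
convexity, the trace $\varphi$ of $\bar\Phi$ takes values in $C$.
Harmonicity of $u$ means that
$(\partial_t^2+\kappa\partial_t+\Delta_S+\lambda_\gamma)\Phi=0$.
Hence
\begin{align*}
f:=(\Delta_S+\lambda_\gamma)\bar\Phi
=\int(\chi'-\kappa\chi)\,\partial_t\Phi\,dt,\qquad
\|f\|_{L^2(S)}^2\le MJ.
\end{align*}
The map $\Phi_0=\bar\Phi-E_\gamma\varphi$ vanishes on $\Sigma$. As
$\lambda_\gamma$ is not a Dirichlet eigenvalue,
$\|\Phi_0\|_{L^2}\le M\|f\|_{L^2}$. It follows that
\begin{align*}
q_\gamma(\bar\Phi)=Q_\gamma(\varphi)+q_\gamma(\Phi_0)
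\ge-\int_Sf\cdot\Phi_0\ge-MJ.
\end{align*}
Furthermore,
\begin{align*}
\int\chi\,q_\gamma(\Phi)\,dt
=q_\gamma(\bar\Phi)+\int\chi\,q_\gamma(\Phi-\bar\Phi)\,dt
\ge q_\gamma(\bar\Phi)-\lambda_\gamma J.
\end{align*}
Since $W$ is nondecreasing, \eqref{weiss} now gives
\begin{align*}
W(s+1)\ge\int\chi W\,dt\ge-A\,(W(s+1)-W(s))
\end{align*}
with $A=A(n,\gamma)$. The nonincreasing function $W_-=\max\{-W,0\}$
therefore satisfies $W_-(s+1)\le\frac A{1+A}W_-(s)$. Summing the
geometric series, we obtain
\begin{align*}
h(\log R)\ge h(t)-2\int_t^{\log R}W_-\ge h(t)-2(1+A)W_-(t).
\end{align*}
By hypothesis, $W_-(t)\le\epsilon h(t)$. It suffices to take
$\epsilon=1/(4+4A)$.
\end{proof}

The last lemma simplifies the constraint at points of low frequency.

\begin{lemma}\label{lem reduce}
Let $C\subset\mathbb R^m$ be a pointed polyhedral cone with nonempty
interior, and let $\mu_0<1+\alpha_n(C)$. There is $\rho\in(0,1/2]$
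with the following property. Every nonzero solution for $C$ in
$B_1^+$ with $\mu(1)\le\mu_0$ is a solution in $B_\rho^+$ either for
a cone $T_pC$ with $p\ne0$ or for a proper face of $C$.
\end{lemma}

\begin{proof}
Suppose the solutions $u_j$ violate this with $\rho=1/j$. Normalize
them by $\int_S|u_j|^2=1$. They are bounded in $H^1(B_1^+)$. By
Theorem~\ref{thm lip} and Lemma~\ref{lem diff}, a subsequence
converges to a solution $u$, weakly in $H^1(B_1^+)$ and locally
uniformly in $B_1^+\cup B_1'$. Compactness of the trace gives
$\int_S|u|^2=1$. Hence the frequency of $u$ is at most $\mu_0$.

Consider the maps $u(rX)/a_r$ with $a_r^2=r^{1-n}H(r)$. The frequency
bound makes them locally bounded in $H^1$ as $r\to0$. Along a
subsequence, they converge locally uniformly and locally in $H^1$ to
a nonzero solution $U$ of constant frequency $\mu(0+)\le\mu_0$. Thus
$U$ is one of the maps in assertion~3 of Lemma~\ref{lem hom}. Given
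$\delta>0$, we can fix $r<1$ so that
\begin{align*}
|u_j(rX)/a_r-U(X)|\le\delta\qquad\text{in }B_1^+
\end{align*}
for all large $j$.

Suppose $U$ is a constant $p\ne0$. The cones $C$ and $T_pC$ coincide
near $p$. For small $\delta$, Remark~\ref{rem pointwise} shows that
$u_j$ is a solution for $T_pC$ in $B_r^+$. Suppose instead that
$U=-y\nu$. The face $F=C\cap\nu^\perp$ is proper because $\nu\ne0$
and $C$ has interior points. For small $\delta$, Lemma~\ref{lem face}
shows that $u_j$ maps $B_{r/2}'$ into $F$. It is then a solution for
$F$ in $B_{r/2}^+$. Both conclusions contradict the choice of $u_j$
when $j$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm poly}.]
The bounds $0<\alpha\le1/2$ follow from Lemma~\ref{lem hom}. Put
$\gamma=1+\alpha$. Call a polyhedral cone \emph{good} if the pointed
part $C$ of each of its tangent cones is $\{0\}$ or satisfies
$\alpha_n(C)\ge\alpha$. Every $T_pK$ is good, since its tangent cones
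are tangent cones of $K$. Tangent cones and pointed parts of good
cones are good. So is any face $F$ of a good cone $T$. Indeed, for
$p\in F$, the cones $T_pF\subset T_pT$ have the same maximal linear
subspace, namely the span of the smallest face containing $p$. The
pointed part of the first is thus contained in that of the second.

We claim that every solution for a good cone $T$ satisfies
\begin{align}\label{claim}
\|u\|_{C^{1,\alpha}(B_{1/2}^+)}\le M\|u\|_{L^2(B_1^+)}.
\end{align}
From now on, $M$ may depend on $n$, $\alpha$, and $T$. We argue by
induction on the dimension of the pointed part $C$ of $T$. The
component of $u$ in the maximal linear subspace of $T$ satisfies the
zero Neumann condition. The component orthogonal to the span of $T$
satisfies the zero Dirichlet condition. Both obey~\eqref{claim} by
reflection, which settles the case $C=\{0\}$. The remaining component
is a solution for $C$. So we may assume that $T=C$ has nonempty
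interior, and that $\|u\|_{L^2(B_1^+)}=1$.

The form $Q_\gamma$ is nonnegative on $C$-valued maps. Take
$\epsilon$ from Lemma~\ref{lem growth}, and take $\rho$ from
Lemma~\ref{lem reduce} with $\mu_0=\gamma-\epsilon$. Fix
$x_0\in B_{3/4}'$, and let $\mu$ and $h$ be centered at $x_0$. Define
$r_0$ as the infimum of those $r\in(0,1/8]$ for which
$\mu(r)\ge\mu_0$. If there are none, put $r_0=1/8$.

The even extension of $|u|^2$ is subharmonic, so
$h(\log\frac18)\le M$. Lemma~\ref{lem growth} gives $h(\log r)\le M$
for positive $r\in[r_0,1/8]$. Using subharmonicity once more, we get
\begin{align}\label{large scales}
\sup_{B_{r/2}^+(x_0)}|u|\le Mr^\gamma
\end{align}
for these $r$. We will deduce that some affine map $P_{x_0}$
satisfies
\begin{align}\label{expansion}
\sup_{B_r^+(x_0)}|u-P_{x_0}|\le Mr^\gamma,\qquad0<r\le1/16.
\end{align}

If $r_0=0$, take $P_{x_0}=0$. Otherwise, $\mu(r_0)\le\mu_0$. By
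Lemma~\ref{lem reduce}, the restriction of $u$ to
$B_{\rho r_0}^+(x_0)$ is a solution for one of finitely many good
cones whose pointed parts have smaller dimension. The rescaled
induction hypothesis and~\eqref{large scales} give
\begin{align*}
|u(x_0)|\le Mr_0^\gamma,\qquad|\nabla u(x_0)|\le Mr_0^\alpha,\qquad
[\nabla u]_{C^\alpha(B_{\rho r_0/2}^+(x_0))}\le M.
\end{align*}
Let $P_{x_0}$ be the first-order Taylor polynomial of $u$ at $x_0$.
The third bound yields~\eqref{expansion} for $r\le\rho r_0/2$. For
larger $r$, both $|u|$ and $|P_{x_0}|$ are at most $Mr^\gamma$, by
\eqref{large scales} and the first two bounds.

Interior estimates for the harmonic map $u-P_{x_0}$ turn
\eqref{expansion} into
\begin{align*}
|\nabla^2u(x_0,y)|\le My^{\alpha-1},\qquad
x_0\in B_{3/4}',\quad0<y\le1/32.
\end{align*}
Join two nearby points at distance $d$ by a path that rises by $d$,
crosses over, and descends. Integration along this path bounds the
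difference of their gradients by $Md^\alpha$. Together with interior
estimates away from $\{y=0\}$, this proves~\eqref{claim}.

Now let $u$ be a solution for $K$, let $x_0\in B_1'$, and put
$p=u(x_0)$. The sets $K$ and $p+T_pK$ coincide near $p$. By
continuity and Remark~\ref{rem pointwise}, $u-p$ is a solution for
$T_pK$ in a small half-ball about $x_0$. Estimate~\eqref{claim} gives
the asserted regularity.

Finally, choose $p$ with $\alpha_n(C_p)=\alpha$, and let $U$ be the
homogeneous solution for $C_p$ provided by Lemma~\ref{lem hom}. Its
values lie in the span of $C_p$, so it is also a solution for $T_pK$.
For small $\sigma>0$, the map $p+\sigma U$ is a solution for $K$ in
$B_1^+$. As $U$ is nonzero and homogeneous of degree $1+\alpha$, this
map is not of class $C^{1,\beta}$ near $0$ for any $\beta>\alpha$.
\end{proof}

\begin{remark}
Suppose $C$ is carried into a nonnegative orthant of some dimension
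by a linear isometry of its span. Then $Q_\gamma$ splits into scalar
forms, and the theorem of~\cite{AC04} gives $\alpha_n(C)=1/2$ for all
$n$. We have no closed formula for $\alpha_n(C)$ for general $C$ when
$n\ge3$.
\end{remark}

Combining Theorem~\ref{thm poly} with Lemma~\ref{lem hom}, we obtain
two corollaries. The first is explicit.

\begin{corollary}
Let $n=2$, and let $K$ be a polyhedron. Solutions for $K$ are of
class $C^{1,\alpha}$ up to the flat boundary with
$\alpha=\min\{1/2,\,1-\theta^*(K)/\pi\}$. This exponent is optimal.
\end{corollary}

The second shows that, in every dimension, the exponent degenerates
exactly when some pointed part $C_p$ opens up toward the angle $\pi$.

\begin{corollary}
For every polyhedron $K\subset\mathbb R^m$, the optimal H\"older
exponent of the gradient lies between $c_n(\pi-\theta^*(K))$ and
$(\pi-\theta^*(K))/\pi$. The constant $c_n$ is independent of $m$ and
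of the number of faces.
\end{corollary}

\section{Two examples}\label{sec ex}

Theorem~\ref{thm lip} provides the normal derivative at every
boundary point. We now show that a tangential derivative may fail to
exist, even from one side. The example is planar, and adding idle
variables extends it to every $n$.

\begin{theorem}\label{thm spiral}
Let $n=2$. There are a compact convex set $K\subset\mathbb R^3$ and a
solution $u$ for $K$ in a half-disc about $0$ such that every vector
$(\cos\tau,\sin\tau,0)$ is a limit point of $(u(x,0)-u(0))/x$ as
$x\to0+$.
\end{theorem}

\begin{proof}
Let $z=x+iy$ range over $B_r^+$, where $r$ is small. Using principal
branches, define
\begin{align*}
Z&=\log(i/z),\qquad T=\log\log Z,\qquad V=(\log Z)^{-1/2},\\
\Psi&=e^V(\cos T,\sin T,i),\qquad u=\re\int_0^z\Psi.
\end{align*}
Both $V$ and $\im T$ tend to $0$ with $z$. Hence $u$ is harmonic and
Lipschitz. It is smooth up to the real axis away from $0$, with
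$\partial_xu=\re\Psi$ and $-\partial_yu=\im\Psi$.

On the real axis, write $T=\tau+i\beta$ and $s=-\im V$. Put
$\ell=\log(1/|x|)$ and $\delta=1/(\ell\log\ell)$. Since
$Z=\ell\pm i\pi/2$ there, $\tau$ is even, $\beta$ and $s$ are odd,
and $s>0$ for $x>0$. Differentiation and Taylor expansion give, as
$x\to0$,
\begin{align}\label{asympt}
|\beta|+|s|=O(\delta),\qquad|T'|=O\Bigl(\frac\delta{|x|}\Bigr),\qquad
s'=\Bigl(\frac\pi4+o(1)\Bigr)\frac{\delta^2\sqrt{\log\ell}}{|x|}.
\end{align}
Introduce the orthonormal vectors
\begin{align*}
a=(\cos\tau,\sin\tau,0),\qquad
b=\frac{(-\sinh\beta\sin\tau,\,\sinh\beta\cos\tau,\,1)}{\cosh\beta},
\end{align*}
and set $t=a\cos s+b\sin s$ and $\nu=b\cos s-a\sin s$. Then
\begin{align*}
\partial_xu=\rho\,t,\qquad-\partial_yu=\rho\,\nu,\qquad
\rho=e^{\re V}\cosh\beta.
\end{align*}
We have $\rho\to1$ as $x\to0$, so we may assume $1/2\le\rho\le2$.

Let $K$ be the convex hull of $u([-r,r])$. By
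Remark~\ref{rem pointwise}, $u$ is a solution for $K$ provided that
\begin{align}\label{support}
\nu(x)\cdot(u(\xi)-u(x))\ge0\qquad\text{for }0<|x|<r,\ |\xi|\le r.
\end{align}
Changing the sign of the argument multiplies both $u$ and $\nu$ by
the matrix $\mathrm{diag}(-1,-1,1)$. So we may take $x>0$. The
left-hand side of~\eqref{support} equals $\int_x^\xi\rho G$, where
$G(\xi)=\nu(x)\cdot t(\xi)$.

We have $t'=s'\nu+a'\cos s+b'\sin s$ and $|a'|+|b'|=O(|T'|)$. The
third component of $a'$ is zero, while $\nu=(0,0,1)+O(\delta)$.
Therefore,
\begin{align*}
G'(\xi)=s'(\xi)\,\nu(x)\cdot\nu(\xi)
+O\Bigl((\delta(x)+\delta(\xi))\frac{\delta(\xi)}{|\xi|}\Bigr).
\end{align*}
If $|\xi|\ge x^2$, then $\ell(\xi)\le2\ell(x)$, and hence
$\delta(x)=O(\delta(\xi))$. The factor $\sqrt{\log\ell}$
in~\eqref{asympt} absorbs the error once $r$ is small. We obtain
\begin{align*}
G'(\xi)\ge s'(\xi)/2>0\qquad\text{for }x^2\le|\xi|\le r.
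\end{align*}
Since $G(x)=0$, the function $G$ is positive on $(x,r]$ and negative
on $[x^2,x)$. This proves~\eqref{support} for $\xi\ge x^2$.

Next, $t(x^2)-t(-x^2)$ is a positive multiple of $(0,0,1)$. Thus
$G(-x^2)<G(x^2)<0$, and $G$ is negative on $[-r,-x^2]$. On
$[x/4,x/2]$, we have
$G\le-(s(x)-s(x/2))/2\le-\ell(x)^{-3}$. For $\xi<x^2$, it follows
that
\begin{align*}
\int_x^\xi\rho G\ge\frac x{8\,\ell(x)^3}-4x^2>0.
\end{align*}
This completes the verification of~\eqref{support}.

For each fixed $\sigma\in(0,1)$, the difference
$\tau(\sigma x)-\tau(x)$ tends to $0$ as $x\to0+$. Dominated
convergence gives $u(x)/x-a(x)\to0$. Since $\tau$ is continuous and
tends to infinity, the theorem follows.
\end{proof}

\begin{remark}
The squares of the components of $\Psi$ add up to zero. Thus $u$ is a
conformal minimal immersion. Its free boundary lies on $\partial K$
and has no tangent at $u(0)$.
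\end{remark}

In the scalar problem, the least regular homogeneous solution depends
on only two variables. Our second example shows that this fails for
systems. It is built from a nonnegative positive definite kernel on
the circle, as in the linear programming method of~\cite{DGS77}.

\begin{theorem}\label{thm psd}
Let $C$ be the cone of nonnegative definite symmetric $3\times3$
matrices, with the scalar product $\mathrm{tr}(AB)$. Then
$\alpha_2(C)=1/2$, whereas $\alpha_n(C)<1/2$ for $n\ge3$. In
particular, for every $n\ge3$, some solution for $C$ is not of class
$C^{1,1/2}$.
\end{theorem}

\begin{proof}
The opening of $C$ is $\pi/2$, so $\alpha_2(C)=1/2$. By
Lemma~\ref{lem hom} and continuity in $\gamma$, it suffices to find a
$C$-valued $\varphi$ with $Q_{3/2}(\varphi)<0$ when $n=3$.

Parametrize the circle $\Sigma$ by an angle $t$. Let
$\zeta(t)=(1,\cos t,\sin t)$ and $\varphi=\zeta\otimes\zeta$. Then
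\begin{align*}
\varphi(t)\cdot\varphi(s)=(1+\cos(t-s))^2
=\tfrac32+2\cos(t-s)+\tfrac12\cos2(t-s).
\end{align*}
Hence $\|\varphi_k\|^2/(2\pi)$ equals $3/2$, $2$, $1/2$ for
$k=0,1,2$, and it vanishes for $k>2$. Formula~\eqref{symbol} implies
$\Lambda_k\Lambda_{k+1}=(k-\gamma)(k+\gamma+n-2)$. For $n=3$ and
$\gamma=3/2$, we get
\begin{align*}
\Lambda_0=18\,\frac{\Gamma(3/4)^2}{\Gamma(1/4)^2},\qquad
\Lambda_1=-\frac{15}{4\Lambda_0},\qquad
\Lambda_2=\frac7{15}\Lambda_0.
\end{align*}
Consequently,
\begin{align*}
\frac{Q_{3/2}(\varphi)}{2\pi}=\frac{26}{15}\Lambda_0
-\frac{15}{2\Lambda_0}=\frac{52\Lambda_0^2-225}{30\Lambda_0}.
\end{align*}
The bounds $\Gamma(1/4)>3.62$ and $\Gamma(3/4)<1.226$ give
$\Lambda_0<2.07$. Thus $52\Lambda_0^2<223$, and
$Q_{3/2}(\varphi)<0$.
\end{proof}

\end{document}
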